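# Random Predetermined Stepsizes Beat the Silver Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** For gradient descent with a deterministic predetermined schedule, the optimal rate on smooth convex functions is the silver rate $\Theta(N^{-p})$, where $p=\log_2(1+\sqrt2)\approx1.2716$. We show that a schedule drawn at random before the run, independently of the objective, has expected last-iterate error $O(N^{-1.3})$ on every smooth convex function. The same construction gives iteration complexity $O(\kappa^{10/13}\log(1/\varepsilon))$ under strong convexity and the anytime rate $O(n^{-26/23})$. All three bounds are polynomially better than the known lower bounds for deterministic schedules. This answers a question of Altschuler and Parrilo. The proof uses a new composition rule: a coin chooses between two schedules whose long steps interlace, and each trajectory is certified using points of the other.

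## 1. Introduction

Let $f:\mathbb R^d\to\mathbb R$ be convex and $L$-smooth, with minimizer $x_*$ and minimum $f_*$. Put $D=\|x_0-x_*\|$. Gradient descent with schedule $h$ is

$$x_{i+1}=x_i-\frac{h_i}{L}\nabla f(x_i).$$

The schedule is *predetermined*: it does not depend on $f$, on $x_0$, or on the observed gradients.

### Previous results

Altschuler and Parrilo [2, 3] introduced the silver schedule, which has rate $O(N^{-p})$. Zhang and Jiang [4] and Grimmer, Shu and Wang [5] extended it to all horizons by recursive composition. The value of their symmetric construction is

$$U_1=1,\qquad U_N=\max_{1\le i<N}\mathcal K(U_i,U_{N-i}),\qquad \mathcal K(u,v)=\frac{u+v+\sqrt{u^2+6uv+v^2}}2 .$$

Liu, Chen, Jiang and Wang [1] solved this recursion. Their main result is the tight bound

$$f(x_{N-1})-f_*\le\frac1{2U_N-1}\cdot\frac{LD^2}2,\qquad U_N=N^p\,\Phi(\log_2N), \tag{1}$$

where $\Phi$ is periodic and $0.99<\Phi\le1$ [1, Theorem 4.1 and Appendix D.8]. The best known deterministic schedules are the asymmetric ConPD/OBS-F schedules. They replace $1/(2U_N-1)$ by a coefficient that is asymptotically about $0.42N^{-p}$ and is always at least $0.4208N^{-p}$ [1, 5].

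The deterministic exponents are now known to be optimal.

- **Convex case.** Jeong and Hong [7], sharpening Ye and Liu [6], proved that every deterministic real schedule has worst-case error $\Omega(N^{-p})LD^2$.
- **Strongly convex case.** For condition number $\kappa\ge2$, the optimal deterministic complexity is $\Theta(\kappa^{1/p}\log(1/\varepsilon))$, where $1/p\approx0.7864$. The upper bounds are in [2, 12] and the lower bounds in [7, 8].
- **Anytime case.** For a single infinite nonnegative schedule, the optimal exponent is $2p/(1+p)\approx1.1195$. The upper bound is in [9] and the lower bound in [6].

For random stepsizes, Altschuler and Parrilo [10] obtained full acceleration on *separable* strongly convex functions. They asked: "can any randomized stepsize schedule improve over the Silver Convergence Rate for general convex functions?" To my knowledge, this question has remained open.

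### New results

Below, expectations are over the schedule only. The schedule's distribution does not depend on $f$, $x_0$ or $d$.

**Theorem 1.** For $N\ge1$ let

$$K_N=\max\{U_N,\ 0.8\,N^{1.3}\}.$$

There is an explicit, finitely supported distribution on nonnegative schedules with $N-1$ steps such that, for every convex $L$-smooth $f$ with a minimizer and every $x_0$,

$$\mathbb E f(x_{N-1})-f_*\le\frac1{2K_N-1}\cdot\frac{LD^2}2 . \tag{2}$$

A one-dimensional Huber function attains equality. Moreover,

$$\mathbb E\|\nabla f(x_{N-1})\|^2\le\min\left\{\frac{L^2D^2}{K_N^2},\ \frac{2L\,(f(x_0)-f_*)}{K_N}\right\}. \tag{3}$$

**Theorem 2.** Let $\kappa\ge1$ and $0<\varepsilon<1$. There is a random predetermined schedule with

$$n\le(2.5\kappa)^{10/13}\lceil\log_4(1/\varepsilon)\rceil$$

steps such that $\mathbb E\|x_n-x_*\|^2\le\varepsilon D^2$ for every $L$-smooth, $L/\kappa$-strongly convex $f$ and every $x_0$.

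**Theorem 3.** There are an infinite random predetermined schedule and an absolute constant $C$ such that

$$\mathbb Ef(x_n)-f_*\le C\,n^{-26/23}LD^2$$

for every $n\ge1$, every convex $L$-smooth $f$ with a minimizer, and every $x_0$.

| Setting | Optimal deterministic exponent | This paper |
|---|---|---|
| Error at a given horizon | $N^{-1.2715\ldots}$ | $N^{-1.3}$ |
| Strongly convex complexity | $\kappa^{0.7864\ldots}$ | $\kappa^{0.7692\ldots}$ |
| Anytime error | $n^{-1.1195\ldots}$ | $n^{-1.1304\ldots}$ |

**Scope.** The function is fixed independently of the draw. By [7], no improvement of the exponent is possible if $f$ may be chosen after seeing the schedule.

Markov's inequality converts these results into probability bounds. For example, replacing $\varepsilon$ by $\varepsilon\delta$ in Theorem 2 gives $\|x_n-x_*\|^2\le\varepsilon D^2$ with probability at least $1-\delta$.

Bound (2) is never worse than (1), and it is strictly better for $N\ge2600$. It is better than the OBS-F bound for $N\ge2\cdot10^6$. I do not claim that the exponent $1.3$ is optimal.

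**Idea.** The hard instances in [6, 7] are built around the positions of the long steps. We use two schedules that have the same total stepsize but take their long steps at interlacing positions. Since both run on the same function, convexity inequalities hold *between* their trajectories. These inequalities show that no function is worst-case for both, which permits a longer final joining step. Combining randomness with such consistency conditions was suggested as an open direction in [10].

The proofs use only standard facts about smooth convex functions and the bound $U_N\ge0.99N^p$ from [1]. That bound affects only the constants.

## 2. Blocks

Replacing $f$ by $f/L$, assume $L=1$. Write

$$x^+=x-\nabla f(x),\qquad Z=\{x^+:x\in\mathbb R^d\},\qquad \varphi(x^+)=f(x)-\tfrac12\|\nabla f(x)\|^2 .$$

The standard interpolation inequality (see [11]) is

$$f(w)\ge f(x)+\langle\nabla f(x),w-x\rangle+\tfrac12\|\nabla f(w)-\nabla f(x)\|^2 .$$

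With $y=w^+$, it rearranges to

$$\varphi(y)\ge\varphi(x^+)+\langle\nabla f(x),\,y-x^+\rangle\qquad(x\in\mathbb R^d,\ y\in Z). \tag{4}$$

Applying this in both directions shows that $\varphi$ is well defined on $Z$. Also $x_*\in Z$ and $\varphi\ge\varphi(x_*)=f_*$.

The *mass* of a nonnegative schedule $(h_0,\dots,h_{n-1})$ is $K=1+\sum_{i<n}h_i$. For a run of this schedule, put $g_i=\nabla f(x_i)$ and use the convention $h_n=1$. The run has *endpoint* $z=x_n^+$, final gradient $g=g_n$, and $G=\|g\|^2$. Its *energy* is

$$\mathcal E=\sum_{i=0}^{n}h_i\Big[2\big(\varphi(x_i^+)-\varphi(z)\big)+(2-h_i)\|g_i\|^2\Big]. \tag{5}$$

With $x_{n+1}:=z$, we have for $0\le i\le n$

$$\|x_i-y\|^2-\|x_{i+1}-y\|^2=2h_i\langle g_i,x_i^+-y\rangle+h_i(2-h_i)\|g_i\|^2 .$$

Summing and applying (4) gives

$$\|x_0-y\|^2-\|z-y\|^2\ge2K\big(\varphi(z)-\varphi(y)\big)+\mathcal E\qquad(y\in Z). \tag{6}$$

**Definition.** A *$K$-block* is a random nonnegative schedule that takes finitely many values, each of mass $K$, and satisfies

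$$\mathbb E\,\mathcal E\ge K^2\,\mathbb EG$$

for every convex $1$-smooth $f$ and every $x_0$. Its *size* is one plus its maximum number of steps.

Appending zero steps changes neither the mass, the final iterate, nor the energy. The empty schedule has $\mathcal E=G$, so it is a $1$-block of size one.

In terms of $f$, the block condition reads

$$\mathbb E\sum_{i<n}h_i\Big[2\big(f(x_i)-f(x_n)\big)+(1-h_i)\|g_i\|^2\Big]\ge K(K-1)\,\mathbb EG. \tag{7}$$

For deterministic schedules, this is the "primitive" condition of Zhang and Jiang [4]. We require it only in expectation.

**Lemma 4.** Every $K$-block satisfies

$$\mathbb Ef(x_n)-f_*\le\frac{D^2}{2(2K-1)},\qquad \mathbb EG\le\frac{D^2}{K^2},\qquad \mathbb EG\le\frac{2(f(x_0)-f_*)}K .$$

*Proof.* Taking $y=x_*$ in (6) gives

$$D^2\ge\mathbb E\big[\|z-x_*\|^2+2K(\varphi(z)-f_*)+K^2G\big].$$

This proves the second bound. By (4),

$$\|z-x_*\|^2+(K-1)^2G\ge2(K-1)\langle g,z-x_*\rangle\ge2(K-1)(\varphi(z)-f_*).$$

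Hence

$$D^2\ge(2K-1)\,\mathbb E\big[2(\varphi(z)-f_*)+G\big]=2(2K-1)\big(\mathbb Ef(x_n)-f_*\big).$$

Finally, take $y=x_0^+$ in (6) and use $\varphi(z)\ge f_*$. This gives $K^2\,\mathbb EG\le2K(f(x_0)-f_*)-(K-1)\|g_0\|^2$. ∎

**Lemma 5.** If a $K$-block of size $N$ exists and $1\le K'\le K$, then a $K'$-block of size at most $N$ exists.

*Proof.* For $K'=1$, use the empty schedule. Otherwise let $h$ be the given block and put $\lambda=(K'-1)/(K-1)\in(0,1]$.

By (6) with $y=z$ and Cauchy–Schwarz,

$$\mathcal E\le\|x_0-z\|^2=\Big\|\sum_{i\le n}h_ig_i\Big\|^2\le K\sum_{i\le n}h_i\|g_i\|^2 .$$

So every $K$-block satisfies

$$\mathbb E\sum_{i<n}h_i\|g_i\|^2\ge(K-1)\,\mathbb EG. \tag{8}$$

Running $\lambda h$ on $f$ is the same as running $h$ on the convex $1$-smooth function $\lambda f$. Apply (7) and (8) to $h$ and $\lambda f$, and add $(1-\lambda)/\lambda$ times the second inequality to the first. In terms of the gradients of $f$, the result is

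$$\mathbb E\sum_{i<n}\lambda h_i\Big[2\big(f(x_i)-f(x_n)\big)+(1-\lambda h_i)\|g_i\|^2\Big]\ge K'(K'-1)\,\mathbb EG .$$

This is (7) for $\lambda h$. ∎

## 3. Extending a run by one segment

Consider a possibly random run of fixed mass $s$, with data $z,g,G,\mathcal E$. For $m>0$, an *$(m,v)$-segment* consists of one step $1+m$ followed by an independent $v$-block. This block starts at $x'=z-mg$. Let $\mathcal E_b$ be its own energy.

Put $t=m+v$. The extended run has mass $s'=s+t$. Denote its data by $z',G',\mathcal E'$, and define

$$H=\frac{\varphi(z)-\varphi(z')}t,\qquad S=(v^2-m^2)H+m^2G-\mathcal E_b .$$

The next lemma holds for each realization. In particular, $y$ may be random and may come from a different trajectory.

**Lemma 6.** We have $S\ge0$ and

$$-S/t^2\le H\le G+S/t^2 . \tag{9}$$

For $y\in Z$ and $a,b\ge0$ with $a+b=t$, put

$$\begin{aligned}
P&=\|z-y\|^2-2a\big(\varphi(z)-\varphi(y)\big)+a^2H,\\
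Q&=\|y-z'\|^2-2b\big(\varphi(y)-\varphi(z')\big)+b^2H .
\end{aligned}$$

Then

$$P-Q\ge-S,\qquad P\ge-\big(1-b^2/t^2\big)S. \tag{10}$$

*Proof.* By (4),

$$\|z-y\|^2-\|x'-y\|^2\ge2m\big(\varphi(z)-\varphi(y)\big)-m^2G. \tag{11}$$

Adding (6) for the block that starts at $x'$ gives

$$\|z-y\|^2-\|z'-y\|^2\ge t\big(\varphi(z)+\varphi(z')-2\varphi(y)\big)-S. \tag{12}$$

The choices $y=z'$ and $y=z$ yield

$$t^2H-S\le\|z-z'\|^2\le t^2H+S. \tag{13}$$

Thus $S\ge0$ and $H\ge-S/t^2$. By (4) and (13),

$$2t^2H\le2t\langle g,z-z'\rangle\le t^2G+\|z-z'\|^2\le t^2G+t^2H+S,$$

which completes (9).

Let $\delta=\varphi(z)-\varphi(y)$ and $\delta'=\varphi(y)-\varphi(z')$, so that $\delta+\delta'=tH$. By (12),

$$P-Q\ge t(\delta-\delta')-S-2a\delta+2b\delta'+(a^2-b^2)H=-S .$$

For the last claim, put $\theta=a/t$. Expanding $\|(1-\theta)z+\theta z'-y\|^2\ge0$ gives

$$\|z-y\|^2\ge\theta\big(\|z-y\|^2-\|z'-y\|^2\big)+\theta(1-\theta)\|z-z'\|^2 .$$

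By (12) and (13), the right side is at least

$$\theta(2t\delta-t^2H-S)+\theta(1-\theta)(t^2H-S)=2a\delta-a^2H-\theta(2-\theta)S .$$

Since $\theta(2-\theta)=1-b^2/t^2$, the claim follows. ∎

**Lemma 7.** Let $R,R'>0$ satisfy $R/R'=m/v$, and put $\Lambda=(R+R')/t$. Then

$$\begin{aligned}
\mathbb E[\mathcal E'-R'^2G']\ge{}&\mathbb E[\mathcal E-R^2G]+\big[(R^2-s^2)-(R'^2-s'^2)\big]\mathbb EH\\
&+(\Lambda^2-1)\,\mathbb ES .
\end{aligned} \tag{14}$$

*Proof.* Splitting the sum (5) at the joining step gives

$$\mathcal E'=\mathcal E+2(s+m)tH-m^2G+\mathcal E_b=\mathcal E+(s'^2-s^2)H-S. \tag{15}$$

The new block is independent of its starting point, so $\mathbb E\mathcal E_b\ge v^2\,\mathbb EG'$. Insert this into the definition of $S$ and multiply by $\Lambda^2$. Since $\Lambda m=R$ and $\Lambda v=R'$, we get

$$-R'^2\,\mathbb EG'\ge-R^2\,\mathbb EG+(R^2-R'^2)\,\mathbb EH+\Lambda^2\,\mathbb ES .$$

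Add the expectation of (15). ∎

As a special case we recover the join of [4, 5], now valid for random blocks.

**Corollary 8.** Let $K=\mathcal K(u,v)$ and $m=K-u-v=uv/K$. A $u$-block followed by an $(m,v)$-segment is a $K$-block. In particular, for every $N$ there is a deterministic $U_N$-block of size $N$.

*Proof.* Apply (14) with $R=s=u$ and $R'=s'=K$. The coefficient of $\mathbb EH$ vanishes, $\Lambda>1$, and $S\ge0$. Sizes add under joins, so the last claim follows by induction from the empty schedule. ∎

## 4. The interlacing composition

### Construction

Write $[v]$ for a $v$-block and $\xrightarrow{m}$ for a step of length $1+m$. All blocks are independent. Set

$$V=\frac{35991}{43+6\sqrt7}=611.31\ldots,\qquad W=\frac{27864}{43+17\sqrt2}=415.62\ldots$$

The *odd branch* is

$$[4]\xrightarrow{2}[6]\xrightarrow{6}[18]\xrightarrow{18}[54]\xrightarrow{54}[162]\xrightarrow{837-V}[V].$$

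The *even branch* is

$$[4]\xrightarrow{3/8}\big[\tfrac{21}8\big]\xrightarrow{7/2}\big[\tfrac{21}2\big]\xrightarrow{21/2}\big[\tfrac{63}2\big]\xrightarrow{63/2}\big[\tfrac{189}2\big]\xrightarrow{189/2}\big[\tfrac{459}2\big]\xrightarrow{648-W}[W].$$

The mass of a branch is the sum of all its labels, which is $1161$ in both cases. To *scale by $\sigma$* means to multiply every label by $\sigma$.

**Proposition 9.** Let $\sigma\ge1$, and scale both branches by $\sigma$. Choose the odd branch with probability $7/13$ and the even branch with probability $6/13$, independently of the constituent blocks. The resulting schedule is a $1161\sigma$-block.

### Certificate data

Number the ends of the constituent blocks as *nodes*. The odd branch has nodes $1,3,\dots,11$, and the even branch has nodes $0,2,\dots,12$. Let $s_j$ be the mass accumulated at node $j$, and put $\ell_j=s_j-s_{j-1}$.

For $1\le j\le11$, segment $j$ runs from node $j-1$ to node $j+1$. It has parameters $(m_j,v_j)$, with

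$$t_j=m_j+v_j=\ell_j+\ell_{j+1}.$$

Thus segment $j$ straddles node $j$ of the other branch.

The table lists these data for $\sigma=1$. It also lists auxiliary numbers $B_j$ and $R_j$, and the squares of $\Lambda_j=(R_{j-1}+R_{j+1})/t_j$.

| $j$ | $s_j$ | $\ell_j$ | $B_j$ | $R_j$ | $m_j$ | $v_j$ | $\Lambda_j^2$ |
|---|---|---|---|---|---|---|---|
| 0 | 4 | | $-2$ | $\sqrt2$ | | | |
| 1 | 4 | 0 | 2 | $2\sqrt7$ | 3/8 | 21/8 | 128/9 |
| 2 | 7 | 3 | 7 | $7\sqrt2$ | 2 | 6 | 7 |
| 3 | 12 | 5 | 18 | $6\sqrt7$ | 7/2 | 21/2 | 8 |
| 4 | 21 | 9 | 63 | $21\sqrt2$ | 6 | 18 | 7 |
| 5 | 36 | 15 | 162 | $18\sqrt7$ | 21/2 | 63/2 | 8 |
| 6 | 63 | 27 | 567 | $63\sqrt2$ | 18 | 54 | 7 |
| 7 | 108 | 45 | 1458 | $54\sqrt7$ | 63/2 | 189/2 | 8 |
| 8 | 189 | 81 | 5103 | $189\sqrt2$ | 54 | 162 | 7 |
| 9 | 324 | 135 | 13122 | $162\sqrt7$ | 189/2 | 459/2 | 8 |
| 10 | 513 | 189 | 22599 | $459\sqrt2$ | $837-V$ | $V$ | $(43+6\sqrt7)^2/31^2$ |
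| 11 | 1161 | 648 | 0 | 1161 | $648-W$ | $W$ | $(43+17\sqrt2)^2/24^2$ |
| 12 | 1161 | 0 | 0 | 1161 | | | |

Let $\mu_j=6$ for odd $j$ and $\mu_j=7$ for even $j$. Let

$$\omega_1=\dots=\omega_{10}=1,\qquad\omega_{11}=\omega_{12}=\frac{31}{576},\qquad c_j=\omega_j-(\omega_j-\omega_{j+1})\frac{\ell_{j+1}^2}{t_j^2}.$$

The table satisfies the following exact identities, for all indices at which they are defined:

$$R_j^2=s_j^2+\mu_jB_j,\qquad \frac{m_j}{v_j}=\frac{R_{j-1}}{R_{j+1}},\qquad B_{j-1}+B_j=\omega_j\ell_j^2 . \tag{16}$$

It also satisfies

$$\Lambda_j^2-1\ge\mu_{j+1}c_j\qquad(1\le j\le11). \tag{17}$$

There are three cases to check.

- For $j\le9$, we have $c_j=1$. Inequality (17) is strict for $j=1$ and is an equality for $2\le j\le9$.
- For $j=10$, we have $c_{10}=416/961$. Then (17) reads $2101+516\sqrt7\ge3457$, which holds because $\sqrt7>2.64$.
- For $j=11$, we have $\Lambda_{11}>2$ and $\mu_{12}c_{11}=217/576<1$.

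For general $\sigma$, multiply $s_j,\ell_j,t_j,m_j,v_j,R_j$ by $\sigma$, and multiply $B_j$ by $\sigma^2$. Relations (16) and (17) are unchanged. We use the same letters for the scaled data.

### Proof of Proposition 9

Fix $f$ and $x_0$. For the analysis, run *both* branches from $x_0$. Use the same realization of the first block in both, and independent realizations of all other blocks.

Let $z_j,G_j,\mathcal E_j$ be the data of the run from $x_0$ to node $j$. These data coincide at nodes $0$ and $1$. Let $H_j,S_j$ be the quantities of Section 3 for segment $j$.

**Step 1: an inequality between the branches.** For $1\le j\le12$, put

$$X_j=\|z_{j-1}-z_j\|^2-2\ell_j\big(\varphi(z_{j-1})-\varphi(z_j)\big).$$

Then $X_1=0$ because $z_0=z_1$, and $X_{12}\ge0$ because $\ell_{12}=0$.

Apply Lemma 6 to segment $j$ with $y=z_j$, $a=\ell_j$ and $b=\ell_{j+1}$. Here

$$P=X_j+\ell_j^2H_j,\qquad Q=X_{j+1}+\ell_{j+1}^2H_j .$$

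Add the two inequalities in (10) with the nonnegative weights $\omega_{j+1}$ and $\omega_j-\omega_{j+1}$. This gives

$$\omega_jX_j-\omega_{j+1}X_{j+1}+\big(\omega_j\ell_j^2-\omega_{j+1}\ell_{j+1}^2\big)H_j+c_jS_j\ge0 .$$

By (16), the coefficient of $H_j$ equals $B_{j-1}-B_{j+1}$. Summing over $j$, the $X_j$ telescope:

$$\sum_{j=1}^{11}\Big[(B_{j-1}-B_{j+1})H_j+c_jS_j\Big]\ge\omega_{12}X_{12}-\omega_1X_1\ge0. \tag{18}$$

**Step 2: summing along the branches.** Put

$$Y_j=\frac1{\mu_j}\,\mathbb E\big[\mathcal E_j-R_j^2G_j\big].$$

Apply Lemma 7 to segment $j$ with $(R,R')=(R_{j-1},R_{j+1})$, and divide by $\mu_{j-1}=\mu_{j+1}$. By (16), (17) and $S_j\ge0$,

$$Y_{j+1}-Y_{j-1}\ge\mathbb E\big[(B_{j-1}-B_{j+1})H_j+c_jS_j\big].$$

Summing over $1\le j\le11$ and using (18) gives $Y_{11}+Y_{12}\ge Y_0+Y_1$.

The first block satisfies $\mathbb E\mathcal E_0\ge s_0^2\,\mathbb EG_0$. By (16),

$$Y_0+Y_1\ge-(B_0+B_1)\,\mathbb EG_0=0 .$$

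Put $K=1161\sigma=R_{11}=R_{12}$. Multiplying $Y_{11}+Y_{12}\ge0$ by $42/13$ gives

$$\frac7{13}\,\mathbb E\big[\mathcal E_{11}-K^2G_{11}\big]+\frac6{13}\,\mathbb E\big[\mathcal E_{12}-K^2G_{12}\big]\ge0 .$$

This is the block condition for the randomly chosen branch. ∎

The algorithm runs only the chosen branch. The other branch appears only in the proof.

## 5. Counting steps: proofs of Theorems 1 and 2

Let $q=10/13$. The size of a branch is the sum of the sizes of its blocks. The improved exponent comes from the fact that, in each unscaled branch,

$$\sum_{\text{blocks }[v]}v^q<1161^q . \tag{19}$$

Indeed, $1161^q>227.7$. Using $V<612$ and $W<416$, and bounding each term from above, the two sums are at most

$$\begin{aligned}
\text{odd:}&\quad2.91+3.97+9.24+21.51+50.08+139.21=226.92,\\
\text{even:}&\quad2.91+2.11+6.11+14.21+33.09+65.47+103.45=227.35 .
\end{aligned}$$

**Lemma 10.** For every real $K\ge21$, there is a $K$-block of size at most $(5K/4)^q$.

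*Proof.* First let $21\le K\le9288=8\cdot1161$. Take $N=\lceil(K/0.99)^{1/p}\rceil$, so that $U_N\ge K$. Corollary 8 and Lemma 5 give a $K$-block of size at most $N$.

Since $0.99^{-1/p}<1.008$ and $1/p-q<0.01721$,

$$N/K^q\le1.008\,K^{0.01721}+K^{-q}.$$

The right side is convex in $\log K$. It is less than $1.16$ at $K=21$ and less than $1.181$ at $K=9288$. Since $(5/4)^q>1.187$, the claim holds on this interval.

For $K>9288$, apply Proposition 9 with $\sigma=K/1161>8$, constructing the constituent blocks recursively. Their masses lie between $21$ and $0.53K$. Hence the recursion terminates, and the resulting distribution has finite support. By induction and (19), each branch has size at most

$$\sum_{\text{blocks }[v]}(5\sigma v/4)^q<(5K/4)^q .\qquad∎$$

This bound on the number of steps holds for every outcome of the coins.

**Proof of Theorem 1.** We first exhibit a $K_N$-block of size at most $N$.

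If $K_N=U_N$, use Corollary 8. This case includes every $N\le12$, because $0.8\cdot12^{1.3-p}<0.99$. Otherwise $N\ge13$ and $K_N=0.8N^{1.3}>21$. Lemma 10 then gives a block of size at most $(5K_N/4)^q=N$.

Pad each realization with zero steps to length $N-1$. Lemma 4 gives (2) and (3).

For tightness, take $L=1$, $x_0=1$ and $\eta=1/(2K_N-1)$. Let $f(x)=x^2/2$ for $|x|\le\eta$, and $f(x)=\eta|x|-\eta^2/2$ otherwise. Every realization has total stepsize $K_N-1$. So the iterates stay in $[\eta,1]$ and end at $1-(K_N-1)\eta=K_N\eta$. The value of $f$ there is $\eta/2$, which is equality in (2). ∎

**Proof of Theorem 2.** Take $N=\lceil(2.5\kappa)^q\rceil$, so that $K_N\ge2\kappa$ and $N-1\le(2.5\kappa)^q$. Strong convexity gives $\|x-x_*\|\le\kappa\|\nabla f(x)\|/L$. By (3),

$$\mathbb E\|x_{N-1}-x_*\|^2\le\frac{\kappa^2}{K_N^2}D^2\le\frac{D^2}4 .$$

Concatenate $\lceil\log_4(1/\varepsilon)\rceil$ independent copies of this schedule, and condition on the starting point of each copy. ∎

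## 6. The anytime bound: proof of Theorem 3

We now need to control the iterates inside a block. For a random vector $\xi$, write $\|\xi\|_{L^2}=(\mathbb E\|\xi\|^2)^{1/2}$.

Call a $K$-block *stable* if all its realizations have the same number $n$ of steps and

$$\|x_i-w^+\|_{L^2}\le\|x_0-w^+\|+2K\|\nabla f(w)\| \tag{20}$$

for every convex $1$-smooth $f$, all $x_0,w\in\mathbb R^d$, and all $0\le i\le n$.

**Lemma 11.** In the construction of Section 4, $\mathbb E\mathcal E_j\ge m_{j+1}^2\,\mathbb EG_j$ for $0\le j\le10$.

*Proof.* All inequalities below are homogeneous in $\sigma$, so we write them for $\sigma=1$.

Apply (14) to segment 1 with $(R,R')=(1,7)$. By (9),

$$\mathbb E[\mathcal E_2-49G_2]\ge\mathbb E\big[15(G_0-H_1)+\tfrac{55}9S_1\big]\ge0 .$$

So the prefix ending at node 2 is a block. Segments $2,\dots,8$ satisfy $m_j/v_j=s_{j-1}/s_{j+1}$, so they are joins of the kind in Corollary 8. Hence, for each $j\le9$, the prefix ending at node $j$ is an $s_j$-block. The claim for these nodes follows from $m_{j+1}\le s_j$.

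For node 10, apply (14) to segment 9 with $(R,R')=(189,459)$. Since $513^2-459^2=t_9^2/2$, inequality (9) gives

$$\mathbb E[\mathcal E_{10}-459^2G_{10}]\ge\mathbb E\big[\tfrac12t_9^2H_9+3S_9\big]\ge0 .$$

Finally, $m_{11}<459$. ∎

**Lemma 12.** For every $K\ge1$, there is a stable $K$-block of size at most $C_0K^q$, where $C_0=9288$.

*Proof.* Fix $w$, and write $y=w^+$ and $\gamma=\|\nabla f(w)\|$.

*Base case: $K\le9288$.* Start with the empty schedule and repeatedly apply Corollary 8 with $v=1$. Each join raises the mass by more than one and inserts a step smaller than $2$. Once the mass is at least $K$, scale the steps down as in Lemma 5. This gives a deterministic $K$-block of size at most $C_0$, with all steps in $[0,2]$.

For such steps, the map $x\mapsto x-h_i\nabla f(x)$ is nonexpansive. Therefore $\|x_{i+1}-w\|\le\|x_i-w\|+h_i\gamma$. Since $\|w-y\|=\gamma$, we get $\|x_i-y\|\le\|x_0-y\|+(K+1)\gamma$, which implies (20).

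*Inductive step: $K>9288$.* Apply Proposition 9 with stable constituent blocks, and pad the shorter branch with trailing zero steps. The size bound follows from (19).

To prove (20), condition on the coin. The iterate $x_i$ then belongs to a fixed constituent block, at a fixed position in it. Padding only repeats the last iterate. If this is the first block, (20) holds by induction.

Otherwise, the block has some mass $v$ and starts at $x'=z-mg$, after a prefix of mass $s$. By Lemma 11, the prefix satisfies $\mathbb E\mathcal E\ge m^2\,\mathbb EG\ge0$.

Put $a=\|x_0-y\|$ and $\zeta=\|z-y\|_{L^2}$. By (4), $\mathbb E[\varphi(y)-\varphi(z)]\le\gamma\zeta$. So (6) gives

$$\zeta^2\le a^2+2s\gamma\zeta-\mathbb E\mathcal E,$$

and in particular $\zeta\le a+2s\gamma$. Combining this with (11),

$$\mathbb E\|x'-y\|^2\le\zeta^2+2m\gamma\zeta+m^2\,\mathbb EG\le a^2+2(s+m)\gamma\zeta\le\big(a+2(s+m)\gamma\big)^2 .$$

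Apply the stability of the constituent block conditionally on $x'$, and then Minkowski's inequality. This gives

$$\|x_i-y\|_{L^2}\le a+2(s+m+v)\gamma\le a+2K\gamma .\qquad∎$$

**Proof of Theorem 3.** Start with the empty schedule, of mass $u_0=1$. At stage $r=1,2,\dots$, use Corollary 8 to append an independent stable $r$-block from Lemma 12.

The prefix through stage $r$ is a block of mass $u_r=\mathcal K(u_{r-1},r)\ge u_{r-1}+r$. Hence

$$u_{r-1}\ge1+\frac{r(r-1)}2\ge\frac{r^2}4 .$$

Stage $r$ has joining parameter $m=u_{r-1}r/u_r\le r$. It ends at a deterministic time $n_r\le C_0r^{1+q}$; put $n_0=0$.

Let $n_{r-1}<n\le n_r$, and put $w=x_{n_{r-1}}$ and $\gamma=\|\nabla f(w)\|$. The block of stage $r$ starts at distance $m\gamma$ from $w^+$. Conditionally on the earlier stages, (20) gives

$$\|x_n-w\|_{L^2}\le(1+m+2r)\gamma\le4r\gamma .$$

Smoothness gives $f(x_n)\le f(w)+\frac12\gamma^2+\|x_n-w\|^2$. Applying Lemma 4 to the prefix that ends at $w$, we obtain

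$$\mathbb Ef(x_n)-f_*\le\frac{D^2}{2u_{r-1}}+17r^2\frac{D^2}{u_{r-1}^2}\le\frac{274D^2}{r^2}.$$

Finally, $r\ge(n/C_0)^{1/(1+q)}$ and $2/(1+q)=26/23$. ∎

## 7. What remains open

The optimal exponent for random predetermined schedules is unknown; Theorem 1 shows that it is at least $1.3$. The proof of Proposition 9 applies to any interlacing table that satisfies (16) and (17), has nonnegative nonincreasing weights $\omega_j$, and has $B_j=0$ at its last two nodes. A better table would therefore improve the exponent directly.

The conjecture of [5], that OBS-F is exactly minimax optimal among deterministic schedules, is not addressed here.
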